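\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nm}{\mathrm{N}}
\def\A{\mathbb A}
\def\P{\mathbb P}
\def\F{\mathbb F}
\def\G{\mathbb G}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cV{\mathcal V}

\begin{document}

\title[The Hasse principle for cubic forms]
{The Hasse principle for cubic forms over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cubic forms in at least $15$ variables over the function field of a $p$-adic curve satisfy the Hasse principle with respect to discrete valuations, if $p\neq 3$. We also show that the bound $15$ cannot be lowered, even for nonsingular forms.
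\end{abstract}
\maketitle

\section*{Introduction}

A form over a field is \textit{isotropic} if it has a nontrivial zero. By the Hasse--Minkowski theorem, a quadratic form over a number field is isotropic as soon as it is so over every completion. Selmer's example $3x^3+4y^3+5z^3$ \cite{Selmer} shows that this principle fails for cubic forms, and one is led to ask how many variables are needed to restore it. For nonsingular cubic forms, nine variables suffice over $\Q$ by Hooley \cite{Hooley}, and six suffice over global fields of characteristic $>5$ by Tian \cite{Tian}.

Let now $F$ be the function field of a curve over a $p$-adic field. We say that a form over $F$ is \textit{locally isotropic} if it is isotropic over the completion of $F$ at each of its discrete valuations. Colliot-Th\'el\`ene, Parimala and Suresh \cite[Theorem 3.1]{CTPS} proved, for $p\neq 2$, that locally isotropic quadratic forms in at least $3$ variables are isotropic. They also observed that this is false in $2$ variables \cite[Appendix]{CTPS}.

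\vspace{1em}

We solve the corresponding problem for cubic forms when $p\neq 3$.

\begin{thm}
\label{main}
Let $k$ be a finite extension of $\Q_p$.
\begin{enumerate}[(i)]
\item If $p\neq 3$, every locally isotropic cubic form in $n\geq 15$ variables over the function field of a curve over $k$ is isotropic.
\item There is an elliptic curve over $k$ whose function field carries, for each $n$ with $2\leq n\leq 14$, a nonsingular cubic form in $n$ variables that is locally isotropic but not isotropic.
\end{enumerate}
\end{thm}

In (i), nothing is assumed about the singularities of the form, the reduction of the curve, or the size of the residue field. The local conditions hold automatically if $n\geq 28$, by Lemma \ref{norm}. We do not know whether (i) is true for $p=3$.

The theorem of \cite{CTPS} rests on the patching method of Harbater, Hartmann and Krashen \cite{HH, HHK09}, which applies to homogeneous spaces of rational groups. On a cubic hypersurface, the involutions given by chords can replace the group action. What is left is an obstruction coming from $R$-equivalence over local fields, as happens for tori \cite{tori}. The heart of this article is the following vanishing statement for this obstruction. We call a cubic hypersurface \textit{nondegenerate} if it is geometrically integral, is not a cone, and is smooth in codimension $1$.

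\begin{thm}
\label{local}
Let $K$ be a quadratically closed field of characteristic $0$ that is Henselian for a nontrivial valuation with value group $\Gamma\subset\R$. Assume that ${[\Gamma:3\Gamma]\leq 9}$, and that the residue field is algebraic over $\F_p$ with $p\neq 3$. If $X\subset\P^{n-1}_K$ is a nondegenerate cubic hypersurface and $n\geq 15$, then any two smooth $K$-points of $X$ are $R$-equivalent in the smooth locus of $X$.
\end{thm}

Passing to quadratic closures is harmless, because a cubic form that becomes isotropic over a quadratic extension is already isotropic.

The closest earlier result is due to Madore \cite{Madore}, who showed that $R$-equivalence is trivial on smooth cubic hypersurfaces in at least $12$ variables over $p$-adic fields and over $C_2$ fields. He joins two points through a zero of the form on the intersection of their tangent hyperplanes. Over the fields of Theorem \ref{local}, this argument requires $30$ variables. To reach $15$, we study the case where there is no such zero. The intersection then splits into nine pieces of dimension $\leq 3$, indexed by $(\Z/3)^2$. We join the two points if the piece indexed by $0$ is nonzero, or if two opposite pieces have total dimension $\geq 4$. This accounts for the number $14=2+4\cdot 3$.

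\vspace{1em}

The tools are collected in \S\ref{prelim}. The main one is a norm principle for plane sections (Proposition~\ref{plane}). Theorem \ref{local} is proven in \S\ref{Req}, and Theorem \ref{main} (i) is deduced from it in \S\S\ref{points}--\ref{proof}. The counterexamples are constructed in \S\ref{optimality}.

\subsection*{Notation and conventions}

Fields other than residue fields have characteristic $0$. The Henselization of a field $F$ at a valuation $w$ is denoted by $F_w^h$.

If $f$ is a cubic form on a vector space $V$, we let $D(x;y)$ be the coefficient of $t$ in $f(x+ty)$. It is quadratic in $x$ and linear in $y$, and $D(x;x)=3f(x)$. We use the same letter for a point of the hypersurface $X=\{f=0\}$ and for a vector representing it. The tangent hyperplane at a smooth point $y$ is $T_y=\ker D(y;\cdot)$.

If $f$ is anisotropic in at least $5$ variables, then $X$ is nondegenerate. Otherwise, the intersection of the conjugates of a hyperplane in $X$, or the vertex of $X$, or the codimension $1$ part of its singular locus, would be a nonempty linear subspace of $X$ defined over the ground field.

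We write $\sim$ for $R$-equivalence in the smooth locus of $X$. This relation on smooth points is generated by the pairs $(\gamma(0),\gamma(1))$, where $\gamma:\A^1\dashrightarrow X$ is a rational map. A rational map $\varphi:\A^m\dashrightarrow X$ over a field $K$ \textit{reaches} a smooth point $y\in X(K)$ if $y=\varphi(b)$ for some $b\in K^m$ at which $\varphi$ is defined and smooth.

\section{Preliminaries}
\label{prelim}

\subsection{Cubic forms over Henselian fields}
\label{graded}

Let $(K,v)$ be a Henselian valued field with value group $\Gamma$, whose residue field $\kappa$ has characteristic $\neq 3$. Set $G:=\frac13\Gamma/\Gamma$. For discrete valuations, the next lemma is due to Springer \cite{Springer}.

\begin{lem}
\label{norm}
Let $f$ be an anisotropic cubic form on a $K$-vector space $W$, and set $\nu(x):=v(f(x))/3$.
\begin{enumerate}[(i)]
\item One has $v(D(x;y))\geq 2\nu(x)+\nu(y)$.
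\item There is a basis $(e_i)$ of $W$ such that $\nu(\sum x_ie_i)=\min_i(v(x_i)+\nu(e_i))$.
\item For $\chi\in G$, let $W_\chi$ be the span of the $e_i$ with $\nu(e_i)\in\chi$. After rescaling the~$e_i$, a multiple of $f|_{W_\chi}$ has integral coefficients and anisotropic reduction. In particular, $\dim W_\chi\leq 3$ if $\kappa$ is algebraic over a finite field.
\end{enumerate}
\end{lem}

\begin{proof}
If $x$ and $y$ are independent, the cubic polynomial $f(x+ty)$ is irreducible, so its roots all have the same valuation. This gives (i), hence $\nu(x+y)\geq\min(\nu(x),\nu(y))$.

Let $e\neq 0$, and let $x\in\ker D(e;\cdot)$. As $D(e;x+\lambda e)=3\lambda f(e)$, it follows from (i) that $\nu(x+\lambda e)\leq\nu(\lambda e)$, and therefore that $\nu(x+\lambda e)=\min(\nu(x),\nu(\lambda e))$. We get (ii) by induction. For (iii), rescale the $e_i\in W_\chi$ so that the $\nu(e_i)$ are equal, and divide $f$ by one of the $f(e_i)$. The coefficients are integral by (i), and the reduction is anisotropic by (ii). The last claim is the Chevalley--Warning theorem.
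\end{proof}

Assume in the rest of \S\ref{graded} that $\Gamma$ is a dense subgroup of $\R$ and that $G$ is finite. If a quadratic form $Q$ satisfies $v(Q(x))\geq 2\nu(x)+c$ for all $x\in W$, then
\begin{equation}
\label{polar}
v\big(Q(x+y)-Q(x)-Q(y)\big)\geq\nu(x)+\nu(y)+c,
\end{equation}
as one sees by rescaling $y$ so that $\nu(y)$ is arbitrarily close to $\nu(x)$.

Let $f$ be any cubic form on a $K$-vector space $V$. A \textit{weighted basis} is a basis $(e_i)$ together with weights $\nu_i\in\frac13\Gamma$, such that the coefficient of $x_ix_jx_l$ in $f$ has valuation $\geq\nu_i+\nu_j+\nu_l$. By (\ref{polar}), the basis of Lemma \ref{norm} is weighted, with $\nu_i=\nu(e_i)$.

Choose $\pi_1,\dots,\pi_r\in K^*$ whose valuations form a basis of $\Gamma/3\Gamma$. The field $K':=K(\pi_1^{1/3},\dots,\pi_r^{1/3})$ has residue field $\kappa$. If $\Delta\subset K'^*$ is generated by $K^*$ and the~$\pi_j^{1/3}$, the valuation identifies $\Delta/K^*$ with $G$. Given a weighted basis, pick $\varpi_i\in\Delta$ of valuation $\nu_i$, and let $M\subset V\otimes K'$ be the lattice spanned by the $\varepsilon_i:=e_i/\varpi_i$. The \textit{degree} of $\varepsilon_i$ is the class of $\nu_i$ in $G$. The form $f$ is integral on $M$, and reduces to a form $\bar f$ on a graded $\kappa$-vector space $\bar V=\bigoplus_{\chi\in G}\bar V_\chi$. Two facts will be used freely.
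\begin{enumerate}[(a)]
\item Only monomials of total degree $0\in G$ appear in $\bar f$.
\item If $\varpi\in\Delta$ has class $\chi$, every element of $\bar V_\chi$ lifts to a combination of the $\varepsilon_i$ of degree $\chi$ that lies in $M\cap\varpi^{-1}V$.
\end{enumerate}

\subsection{Chords and tangents}
\label{chords}

Let $X$ be a nondegenerate cubic hypersurface of dimension $\geq 3$ over a field $K$. Koll\'ar \cite[Theorem 1.2]{Kollar} has shown that if $X(K)\neq\varnothing$, then $X$ is unirational over $K$; in particular, it has a smooth $K$-point. The constructions of this paragraph are classical (see \cite{Manin}).

If $x\neq y$ are points of $X$ spanning a line not contained in $X$, we let $x\circ y$ be the third point of $X$ on this line, and we set $t_x(y):=x\circ y$. If the three points are distinct, they are smooth, and the birational involution $t_x$ is a local isomorphism at~$y$. This is the case when $y$ is smooth and $x$ is general.

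\begin{lem}
\label{reach}
Two smooth points $y,y'\in X(K)$ satisfy $y\sim y'$ if and only if some rational map $\A^m\dashrightarrow X$ reaches both of them.
\end{lem}

\begin{proof}
The condition is clearly sufficient. Conversely, let $y=y_0,\dots,y_r=y'$ be smooth points with $r\geq 1$, and let $\gamma_i:\A^1\dashrightarrow X$ satisfy $\gamma_i(0)=y_{i-1}$ and $\gamma_i(1)=y_i$. Let $\varphi:\A^m\dashrightarrow X$ be dominant, let $b_0\in K^m$ be general, and put $u:=\varphi(b_0)$. The involution $\sigma_i(s):=t_{u\circ\gamma_i(s)}$ exchanges $u$ and $\gamma_i(s)$. Set $\tau_i(s):=\sigma_i(s)\sigma_i(0)$ and
$$\Phi(b,s):=\tau_r(s)\cdots\tau_1(s)\,\sigma_1(0)\,\varphi(b).$$
As each $u\circ y_i$ is general, all the involutions in this formula are local isomorphisms at the points where they are evaluated when $(b,s)$ is $(b_0,0)$ or $(b_0,1)$. Hence $\Phi$ is defined and smooth at these two points, and its values there are $y$ and $y'$.
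\end{proof}

Thus a rational self-map of $X$ that is defined at two equivalent points, with smooth images, takes them to equivalent points.

From now on, and until the end of \S\ref{sections}, we assume that $K$ is Henselian for a nontrivial valuation. By Lemma \ref{reach} and the implicit function theorem, the classes of $\sim$ are then open. In particular, they are Zariski dense.

\begin{lem}
\label{tangent}
If $X$ has a singular $K$-point, then all its smooth $K$-points are equivalent. Otherwise, let $y\in X(K)$, and let $z,z'\neq y$ be $K$-points of $X\cap T_y$.
\begin{enumerate}[(i)]
\item If the line $yz$ is not contained in $X$, then $z\sim z'$.
\item If $K$ is quadratically closed, then $z\sim y$.
\end{enumerate}
\end{lem}

\begin{proof}
A singular $K$-point is a double point, and projecting from it shows that $X$ is rational. The first assertion follows, since the classes are Zariski dense.

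For $w\in T_y$, one has $f(ay+w)=aq(w)+f(w)$ with $q(w):=D(w;y)$. We may assume that $q(z)\neq 0$, as the line $yz$ lies in $X$ otherwise. Let $w'\in T_y$ be independent from $y$ and $z$. The formula $w\mapsto f(w)y-q(w)w$ defines a morphism from the line $zw'$ to $X$ that fixes $z$ and sends $w'$ to a point $z''$ of the line $yw'$. Hence $z\sim z''$. For (i), take $w'=z'$: either $z''=z'$, or the line $yw'$ lies in $X$. For (ii), take $w'$ with $q(w')=0$: either $z''=y$, or the line $yw'$ lies in $X$.
\end{proof}

\subsection{Plane sections}
\label{sections}

We keep these hypotheses, and we assume that $K$ is quadratically closed. The idea of moving zero-cycles by residual intersections with auxiliary curves, used in (ii) below, goes back at least to Coray \cite{Coray}.

\begin{prop}
\label{plane}
Let $E\subset X$ be a smooth plane section with $E(K)\neq\varnothing$, and let $h\in\Pic(E)$ be the class of a line.
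\begin{enumerate}[(i)]
\item There is a subgroup $H\subset\Pic^0(E)$ such that $y,y'\in E(K)$ are equivalent on $X$ if and only if $y-y'\in H$. It contains $3y-h$ for all $y\in E(K)$, hence also $3\Pic^0(E)$.
\item If $L/K$ is a cubic extension and $X_L$ contains a line, then $\Nm_{L/K}\Pic^0(E_L)\subset H$.
\end{enumerate}
\end{prop}

\begin{proof}
Every translation of $E$ is the restriction of $t_{x'}t_x$ for some $x,x'\in E(K)$, where $x$ may be chosen general. So translations preserve $\sim$, which proves that $H$ exists. Lemma \ref{tangent} shows that $y\sim h-2y$, whence (i).

For (ii), fix $y\in E(K)$ and $\theta\in L$, both general, and let $\theta_1,\theta_2,\theta_3$ be the conjugates of $\theta$. To a point $P\in X(L)$ with conjugates $P_1,P_2,P_3$, we attach the curve
$$\gamma(t):=y+\sum_i\frac{c_iP_i}{t-\theta_i},\quad\text{where}\quad D(P_i;y)+\sum_{j\neq i}\frac{D(P_i;P_j)}{\theta_i-\theta_j}\,c_j=0\ \text{ for } i=1,2,3.$$
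With $D_{ij}:=D(P_i;P_j)$, this linear system has a unique solution $(c_i)$ provided that $D_{12}D_{23}D_{31}\neq D_{21}D_{32}D_{13}$. The curve $\gamma$ is then defined over $K$. The function $f(\gamma(t))$ has at most simple poles at the $\theta_i$ and vanishes at infinity, so it is equal to $R(t)/\prod_i(t-\theta_i)$ with $\deg R\leq 2$. If $R\neq 0$, let $Z\subset\P^1$ be the divisor of degree $2$ that it defines. If $\gamma(Z)$ consists of two distinct points $z,z'$ spanning a line not contained in $X$, set $\Psi(P):=z\circ z'$. This defines a morphism $\Psi$ to $X$ from an open subset of the Weil restriction $\mathrm{R}_{L/K}X_L$.

We claim that $\Psi$ is defined at a general point $P$ of $\mathrm{R}_{L/K}E_L$. The inequality above holds for general triples of points of $E$, as one checks by taking $P_2=h-2P_1$. The $c_i$ are nonzero, because they are conjugate and $D(P_i;y)\neq 0$. Thus $\gamma$ is not constant, and $R\neq 0$ since $E$ has genus $1$. The vector $\gamma(t)$ never vanishes, as $R$ has no triple root. So $\gamma$ maps $\P^1$ birationally onto a singular plane cubic, which cuts out $2\sum P_i+y+\gamma(Z)$ on $E$. The cubics that cut out a given divisor on $E$ lie in a pencil containing $E$. Only finitely many of them are singular, and each leaves finitely many possibilities for the cross-ratio of $(\theta_1,\theta_2,\theta_3,\infty)$. Hence $\gamma(Z)$ moves in its linear system with $\theta$, and is reduced for general $\theta$. This proves the claim, and shows that $\Psi(P)=2\sum P_i+y-2h$ in $\Pic(E)$.

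Let $Q,Q'\in E(L)$ be general, and put $P:=h-2Q$ and $P':=h-2Q'$. The given line of $X_L$ meets $T_Q$ and $T_{Q'}$, so Lemma \ref{tangent} shows that $P\sim P'$ on $X_L$. By Lemma~\ref{reach}, some $\varphi:\A^m_L\dashrightarrow X_L$ reaches $P$ and $P'$. Composing its Weil restriction with $\Psi$ yields $\Psi(P)\sim\Psi(P')$, that is, $4\Nm_{L/K}(Q-Q')\in H$. By (i), we get $\Nm_{L/K}(Q-Q')\in H$. Every element of $\Pic^0(E_L)$ is such a difference $Q-Q'$, since $E(L)$ is Zariski dense in $\mathrm{R}_{L/K}E_L$.
\end{proof}

\begin{cor}
\label{component}
Assume that the residue field $\kappa$ of $K$ is algebraic over $\F_p$ with $p\neq 3$, and that $X$ contains a line over an unramified cubic extension $L$ of $K$. Let $\Pi$ be a plane, with a basis in which $f|_\Pi$ has integral coefficients and reduces to the equation of a reduced curve $\bar E$. If two $K$-points $y,y'$ of $X\cap\Pi$ reduce to smooth points of $\bar E$ lying on the same irreducible component, then $y\sim y'$.
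\end{cor}

\begin{proof}
By Bertini's theorem, we may perturb the basis so that $E:=X\cap\Pi$ is smooth. By Hensel's lemma, $y$ and $y'$ move to nearby points, which lie in the same classes. Let $\cE$ be the given model of $E$ over the valuation ring of $K$.

The restriction of $\cO_{\cE}(y-y')$ to $\bar E$ is a point of the connected group $\Pic^0_{\bar E/\kappa}$. By Lang's theorem \cite{Lang}, applied over a large finite subfield of $\kappa$, it is the norm of a line bundle defined over the residue field of $L$. This line bundle comes from a divisor supported on the smooth locus, so it lifts to the valuation ring of $L$. Consequently, $\cO_{\cE}(y-y')$ is the product of a norm and of a line bundle that is trivial on $\bar E$. The latter is a cube, because $\Pic(\cE)/3$ injects into $H^2_{\text{\'et}}(\cE,\mu_3)$, which is equal to $H^2_{\text{\'et}}(\bar E,\mu_3)$ by proper base change \cite[Expos\'e XII, Corollaire 5.5]{SGA4}. Proposition~\ref{plane} now shows that $y-y'\in H$.
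\end{proof}

\subsection{A gluing result}
\label{gluing}

Let $k$ be a $p$-adic field with ring of integers $\cO_k$ and uniformizer $\pi$, and let $F$ be the function field of a curve over $k$. A \textit{model} is a regular projective flat $\cO_k$-scheme $S$ with function field $F$, whose reduced special fiber has simple normal crossings. If $\xi$ is a point of the special fiber, $F_\xi^h$ denotes the fraction field of the Henselization of $\cO_{S,\xi}$.

We recall the setting of \cite[\S 3]{HHK15}. For a closed point $P$, let $\hat R_P$ be the completion of $\cO_{S,P}$. A \textit{branch} is a pair $\wp=(P,\eta)$, where $\eta$ is the generic point of a component of the special fiber through $P$; we let $\hat R_\wp$ be the completed localization of $\hat R_P$ along this component. For an irreducible affine open subset $U$ of the special fiber, let $\hat R_U$ be the $\pi$-adic completion of the ring of elements of $F$ that are regular along $U$. The fraction fields of these rings are $F_P$, $F_\wp$ and $F_U$. Let $\cP$ be a finite set of closed points that contains the nodes and meets every component, and let $U$ run over the components of its complement. Then $F$ is the inverse limit of the $F_U$, of the $F_P$ for $P\in\cP$, and of the $F_\wp$ for the branches at these points (\cite[Proposition 6.3]{HH}, \cite[\S 3]{HHK15}).

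The next proof adapts the successive approximation argument of \cite[\S 2]{HHK09}.

\begin{prop}
\label{glue}
Let $X$ be a projective hypersurface over $F$, and let $S$ be a model. Assume given a smooth point $y_\eta\in X(F_\eta^h)$ for each generic point $\eta$ of the special fiber. Assume that for each closed point $P$, some rational map $\varphi_P:\A^m\dashrightarrow X$ over $F_P$ reaches $y_\eta$ over $F_\wp$ for all branches $\wp=(P,\eta)$. Then $X(F)\neq\varnothing$.
\end{prop}

\begin{proof}
Set $d:=\dim X$. Choose $\cP$ so large that, for each $U$ with generic point $\eta$, the coordinates of $y_\eta$ in some affine chart lie in $\hat R_U[1/\pi]$, and some partial derivative of the equation of $X$ at $y_\eta$ is invertible in this ring. Let $x_U$ be the $d$-tuple of the other coordinates, centered at $y_\eta$. If $c\gg 0$, Hensel's lemma provides an inverse $\psi_U:\pi^c\hat R_U^d\to X(F_U)$ to $x_U$. It extends to a bijection from $\pi^c\hat R_\wp^d$ onto a neighborhood of $y_\eta$ in $X(F_\wp)$.

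Let $P\in\cP$. For each branch $\wp$ at $P$, the map $h_\wp:=x_U\circ\varphi_P$ vanishes and is smooth at a point $b_\wp\in F_\wp^m$ above $y_\eta$. As $F_P$ is dense in the product of these $F_\wp$, there is an $m\times d$ matrix $B_P$ over $F_P$ such that $dh_\wp(b_\wp)B_P\equiv 1\bmod\pi$ for all of them. Enlarge $c$, then choose $b_P\in F_P^m$ very close to the $b_\wp$. For $\beta\in\pi^c\hat R_\wp^d$, we get
$$h_\wp(b_P+B_P\beta)=e_\wp+\beta+r_\wp(\beta)\quad\text{and}\quad\varphi_P(b_P+B_P\beta)=\psi_U(e_\wp+\beta+r_\wp(\beta)),$$
where $e_\wp\in\pi^c\hat R_\wp^d$, where $r_\wp(0)=0$, and where $r_\wp(\beta)\equiv r_\wp(\beta')\bmod\pi^{j+1}$ whenever $\beta\equiv\beta'\bmod\pi^j$.

On the special fiber $Y$, choose an effective Cartier divisor $\Theta$ with support $\cP$ such that $H^1(Y,\cO_Y(\Theta))=0$. Let $g_P\in\hat R_P$ lift a local equation of $\Theta$. This vanishing means that the difference map
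$$\prod_U\hat R_U\times\prod_{P\in\cP}g_P^{-1}\hat R_P\longrightarrow\prod_\wp\hat R_\wp$$
is surjective modulo $\pi$. Working modulo $\pi^j$ by induction on $j\geq c$ and passing to the limit, we find $\alpha_U\in\pi^c\hat R_U^d$ and $\beta_P\in\pi^cg_P^{-1}\hat R_P^d$ such that $\alpha_U=e_\wp+\beta_P+r_\wp(\beta_P)$ on each branch. The points $\psi_U(\alpha_U)\in X(F_U)$ and $\varphi_P(b_P+B_P\beta_P)\in X(F_P)$ agree in the $X(F_\wp)$, so they come from a point of $X(F)$.
\end{proof}

\section{$R$-equivalence}
\label{Req}

In this section, we prove Theorem \ref{local}. The group $\Gamma$ is $2$-divisible, hence dense in $\R$, and the residue field $\kappa$ is quadratically closed. We assume that $y_0,y_1\in X(K)$ are inequivalent smooth points, and we seek a contradiction.

\subsection{The line through two inequivalent points}

By Lemma \ref{tangent}, all $K$-points of $X$ are smooth, neither of $y_0$ and $y_1$ lies on the tangent hyperplane at the other, and the equation $f$ of $X$ is anisotropic on $W:=T_{y_0}\cap T_{y_1}$. One has $V=\langle y_0,y_1\rangle\oplus W$ and $\dim W\geq 13$. After rescaling $y_1$ and $f$, we may write
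$$f(ay_0+by_1+w)=ab(a+b)+ab\,\ell(w)+aQ_0(w)+bQ_1(w)+f(w)$$
for $w\in W$, where $\ell$ is linear and the $Q_i$ are quadratic. We use the notation of Lemma \ref{norm} for $W$. As $\dim W>9$, the group $G$ has order $9$.

The third point of $X$ on the line $y_0y_1$ is $y_2:=y_0-y_1$. Proposition \ref{plane} (i), applied to a general plane containing this line, shows that $y_0$, $y_1$ and $y_2$ are pairwise inequivalent.

\begin{lem}
The hypersurface $X$ contains a line over an unramified cubic extension $L$ of $K$. Hence Corollary \ref{component} applies to $X$.
\end{lem}

\begin{proof}
As $\dim W>11$, two distinct summands $W_\chi$ have dimension $\geq 2$. Take two basis vectors in each. By \S\ref{graded} (a), the cubic surface that $X$ cuts out on their span has over $K'$ a reduction of the form $N_1(u)+N_2(u')=0$, where $N_1$ and $N_2$ are irreducible binary cubic forms. This reduction is smooth. The $N_i$ split over the unique cubic extension of $\kappa$; let $L$ be its unramified lift. The line joining a zero of $N_1$ to a zero of $N_2$ lifts uniquely to a line on the surface over $LK'$. The group $\mathrm{Gal}(LK'/L)$ acts on the reduction by rescaling $u$ and $u'$, so it preserves this lift.
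\end{proof}

\begin{lem}
\label{types}
Let $w\in W$ be nonzero. The minimum of the four numbers
$$\nu(w),\quad v(Q_0(w))/2,\quad v(Q_1(w))/2,\quad v(\ell(w))$$
is attained only once, and one of the following holds.
\begin{enumerate}[(I)]
\item It is attained by $\nu(w)$, and $\nu(w)\notin\Gamma$.
\item It is attained by $v(\ell(w))$.
\end{enumerate}
\end{lem}

\begin{proof}
The last three numbers lie in $\Gamma\cup\{\infty\}$, so (I) holds if the minimum is not in~$\Gamma$. Otherwise, rescale $w$ so that the minimum is $0$. In the basis $(y_0,y_1,w)$, the form $f$ reduces to the equation
$$ab(a+b)+\bar\ell\,abt+(\bar Q_0a+\bar Q_1b)t^2+\bar f\,t^3=0$$
of a curve that meets $\{t=0\}$ transversally at the reductions of the $y_i$. By Corollary~\ref{component}, these lie on distinct components. The curve is thus a union of three lines. Two of them are its tangents $\{b=0\}$ and $\{a=0\}$ at the reductions of $y_0$ and $y_1$. So $\bar Q_0=\bar Q_1=\bar f=0$, which is (II).
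\end{proof}

\subsection{Triangles}

\begin{lem}
\label{triangle}
No vector of $W$ has type \textup{(II)}.
\end{lem}

\begin{proof}
Let $x$ have type (II), with $\ell(x)=1$. Then $\nu(x)$ and the $v(Q_i(x))$ are positive. The nonzero vectors of $W':=\ker\ell$ have type (I). If $w\in W'$ and $\nu(w)>0$, then $x+w$ has type (II), so that $Q_i(x+w)-Q_i(x)-Q_i(w)$ has positive valuation. This expression is linear in $w$. As $\Gamma$ is dense, its valuation is $\geq\nu(w)$ for all $w\in W'$. Using also Lemma \ref{norm} (i) and (\ref{polar}), we obtain a weighted basis of $V$ by adding $y_0$, $y_1$ and $x$, with weight $0$, to the basis of $W'$ given by Lemma \ref{norm}.

In the graded reduction, $\bar V_0$ is spanned by $\bar y_0,\bar y_1,\bar x$, and $\bar f$ restricts to $ab(a+b+t)$ on it. This is a triangle, and the $\bar y_i$ are smooth points of its three sides. Let $e_0,e_1,e_2\in\langle y_0,y_1,x\rangle$ lift its vertices.

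The set $\Sigma\subset G\setminus\{0\}$ of degrees occurring in $W'$ has at least $4$ elements, since $\dim W'\geq 12$. We claim that there are $\chi_0,\chi_1,\chi_2\in\Sigma$ such that
\begin{equation}
\label{chi}
\chi_2\in\Z\cdot(\chi_0+\chi_1+\chi_2).
\end{equation}
This is clear if $\Sigma$ contains two opposite elements. If not, $\Sigma$ contains exactly one element of each of the four pairs $\pm\chi$. Having cardinality $4$, it is not an affine subspace of $G$. So there are distinct $\chi_0,\chi_1\in\Sigma$ with $-\chi_0-\chi_1\notin\Sigma$, and we may take $\chi_2:=\chi_0+\chi_1$.

Let $\rho>0$ be small. Let $w_i\in W'$ be a multiple of a basis vector of degree $\chi_i$, with $3\rho<\nu(w_i)<4\rho$. Consider the plane cubic $E$ defined by $f(\sum x_i(e_i+w_i))=0$. By \S\ref{graded} (a), the coefficient of $x_0x_1x_2$ is a unit, that of $x_i^3$ has valuation $\tau_i:=3\nu(w_i)<12\rho$, and the others have valuation $>6\rho$. So $E$ reduces to the triangle. In the chart $x_i=1$, its equation has a unique critical point that reduces to the origin. The coordinates of this point have valuation $>6\rho$, hence the critical value has valuation $\tau_i$. Thus $E$ is smooth, and the nodes of its model have thicknesses $\tau_0,\tau_1,\tau_2$.

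Over the completion of $K$, the curve $E$ is therefore a Tate curve whose period has valuation $\tau:=\tau_0+\tau_1+\tau_2$, and the retraction onto its skeleton induces a surjective morphism $\Pic^0(E)\to\Gamma/\Z\tau$ (see \cite{Tate} and \cite[Chapter 4]{Berkovich}). Its kernel consists of differences of points reducing to the smooth locus of one side, so it is contained in the group $H$ of Proposition \ref{plane}, by Corollary \ref{component}. Let $z,z'\in E(K)$ reduce to general points of the two sides through $\bar e_2$. The image of $z-z'$ is $\pm\tau_2$, which is divisible by $3$ in $\Gamma/\Z\tau$ by (\ref{chi}). Hence $z\sim z'$.

Let $\bar y_i$ lie on the same side as $\bar z$, and let $\bar e_j$ be the opposite vertex. In the basis $(y_i,z,e_j)$, the form $f$ again reduces to the triangle, so $z\sim y_i$ by Corollary \ref{component}. Likewise, $z'\sim y_{i'}$ for some $i'\neq i$. This is a contradiction.
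\end{proof}

\subsection{Twisted cubics}

By Lemma \ref{triangle} and (\ref{polar}), adding $y_0$ and $y_1$ with weight $0$ to the basis of $W$ gives a weighted basis of $V$. In the graded reduction, $\bar V_0=\langle\bar y_0,\bar y_1\rangle$, and $\bar f$ is anisotropic on the other $\bar V_\chi$. Since $\dim W\geq 13$, we may choose $\chi\neq 0$ with
$$\dim\bar V_\chi+\dim\bar V_{-\chi}\geq 4\quad\text{and}\quad\dim\bar V_\chi\leq\dim\bar V_{-\chi}.$$
As these two spaces have total dimension $\leq 6$, we may also choose $\psi\notin\Z\chi$ such that $\Omega:=\bar V_\psi\oplus\bar V_{\psi+\chi}\oplus\bar V_{\psi+2\chi}$ has dimension $\geq 4$.

\begin{lem}
\label{cubic}
There are nonzero $u\in\bar V_\chi$, $u'\in\bar V_{-\chi}$ and $c\in\kappa$ such that $\bar f$ vanishes on $\bar\gamma(t):=\bar y_0+tu+t^2u'+ct^3\bar y_1$.
\end{lem}

\begin{proof}
By \S\ref{graded} (a), there are bilinear forms $g_0,g_1$ on $\bar V_\chi\times\bar V_{-\chi}$ such that
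\begin{equation}
\label{fbar}
\bar f(a\bar y_0+u+u'+b\bar y_1)=ab(a+b)+\bar f(u)+\bar f(u')+ag_0(u,u')+bg_1(u,u').
\end{equation}
We have to solve
\begin{equation}
\label{system}
c+\bar f(u)+g_0=0\quad\text{and}\quad c^2+\bar f(u')+cg_1=0.
\end{equation}
It suffices to find $u\neq 0$ such that the cubic form
$$C_u(u',z):=\bar f(u')+z\,(\bar f(u)z+g_0)\,(\bar f(u)z+g_0-g_1)$$
is isotropic. Indeed, since $\bar f$ is anisotropic on $\bar V_{\pm\chi}$, a nontrivial zero may be normalized by $z=1$, and then $u'\neq 0$ and $c\neq 0$. If $\dim\bar V_{-\chi}=3$, any $u\neq 0$ will do by the Chevalley--Warning theorem.

Otherwise, both spaces have dimension $2$. The coefficient of $z$ in $C_u$ is a binary quadratic form in $u'$ that depends quadratically on $u$. The directional derivatives of $\bar f|_{\bar V_{-\chi}}$ form a hyperplane in the space of binary quadratic forms. As $\kappa$ is quadratically closed, we can choose $u\neq 0$ so that the coefficient of $z$ lies in this hyperplane. A substitution $u'\mapsto u'+zu'_0$ then makes it vanish. If $C_u$ were anisotropic, it would factor over $\bar\kappa$ as $\prod_i(\lambda_i(u')+c_iz)$, because every other plane cubic over a finite field has a point. The $\lambda_i$ are pairwise independent, so the vanishing of the coefficient of $z$ forces all the $c_i$ to be zero. But then $(0,1)$ is a zero of $C_u$.
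\end{proof}

Let $J$ be the space of the polynomials $D(\bar\gamma(t);\xi(t))$, computed for $\bar f$, where $\xi$ has degree $\leq 3$ and coefficients in $\bar V_0\oplus\bar V_\chi\oplus\bar V_{-\chi}$. From now on, $g_i$ stands for $g_i(u,u')$. Set
$$A:=2c+g_0+c^2t^3\quad\text{and}\quad B:=1+(2c+g_1)t^3.$$
By (\ref{fbar}) and (\ref{system}), the values of $D(\bar\gamma;\cdot)$ on $\bar y_0$, $u$, $u'$ and $\bar y_1$ are respectively
$$t^3A,\qquad t^2(cB-2A),\qquad t(A-2cB),\qquad B.$$
Hence $J$ contains $t^iA$ for $1\leq i\leq 6$ and $t^iB$ for $0\leq i\leq 5$. If $A$ and $B$ are independent, $J$ contains all polynomials of degree $\leq 9$. If they are proportional, then $B$ is a scalar multiple of $t^3-s$ for some $s\in\kappa^*$, and $J$ contains all multiples of $B$ of degree $\leq 9$. The space $\Omega$ makes up for the defect in this second case.

\begin{lem}
\label{smooth}
There are $\bar\omega=\omega_0+\omega_1t+\omega_2t^2$ with $\omega_i\in\bar V_{\psi+i\chi}$, and $\bar\xi=(d_0+d_1t^3)\bar y_1$ with $d_i\in\kappa$, such that the map
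$$(\omega,\xi)\longmapsto\bar f(\omega)+D(\bar\gamma;\xi)\in\kappa[t]_{\leq 9}$$
vanishes and is smooth at $(\bar\omega,\bar\xi)$. Here $\omega$ and $\xi$ run over the polynomials of degree $\leq 3$ with coefficients in $\Omega$ and in $\bar V_0\oplus\bar V_\chi\oplus\bar V_{-\chi}$ respectively.
\end{lem}

\begin{proof}
If $A$ and $B$ are independent, take $\bar\omega=\bar\xi=0$. Assume that they are not. By \S\ref{graded} (a), the polynomial $\bar f(\omega_0+\omega_1t+\omega_2t^2)$ is a polynomial of degree $\leq 2$ in $t^3$. Its value at $t^3=s$ is a cubic form $C$ in $(\omega_0,\omega_1,\omega_2)\in\Omega$.

The form $C$ is invariant under $\omega_i\mapsto\zeta^i\omega_i$ for $\zeta\in\mu_3\subset\kappa$. The vertex of $\{C=0\}$ is therefore a graded subspace of $\Omega$, and it is zero since $C$ is anisotropic on the three summands. As $\dim\Omega\geq 4$, the hypersurface $\{C=0\}$ has a $\kappa$-point. If it is singular, it is a double point, and a general line through it yields a smooth $\kappa$-point. Choose $(\omega_0,\omega_1,\omega_2)$ to be a smooth point.

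Then $\bar f(\bar\omega)=-(d_0+d_1t^3)B$ for some $d_i\in\kappa$, which determines $\bar\xi$. At each of the three roots $t_j$ of $B$, the differential of $\bar f|_\Omega$ at $\bar\omega(t_j)$ is nonzero. By interpolation, the differential of $\omega\mapsto\bar f(\omega)$ at $\bar\omega$ is surjective modulo $B$. As $J$ contains the multiples of $B$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\varpi\in\Delta$ have class $\chi$. Lift $\bar\gamma$ as in \S\ref{graded} (b) to $\gamma\in M[t]$ of degree $3$, with $\gamma(\varpi t)\in V[t]$. Let $\delta\in\Delta$ have class $\psi$ and very small positive valuation. Consider the curves
$$\Lambda:=\gamma+\delta\omega+\delta^3\xi,$$
where $\omega,\xi\in M[t]$ have degree $\leq 3$ and only involve the $\varepsilon_i$ whose degrees lie in $\psi+\Z\chi$ and in $\Z\chi$ respectively. Modulo $\delta^4$, one has
$$f(\Lambda)\equiv f(\gamma)+\delta D(\gamma;\omega)+\delta^2D(\omega;\gamma)+\delta^3\big(f(\omega)+D(\gamma;\xi)\big).$$
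The expressions $f(\gamma)$, $D(\gamma;\omega)$ and $D(\omega;\gamma)$ reduce to zero identically in $\omega$, by Lemma~\ref{cubic} and \S\ref{graded} (a). As $v(\delta)$ is small, $\delta^{-3}f(\Lambda)=0$ is a system of ten equations in $(\omega,\xi)$ with integral coefficients, whose reduction is the one of Lemma \ref{smooth}.

Lift $(\bar\omega,\bar\xi)$ as in \S\ref{graded} (b), so that the corresponding curve $\Lambda_0$ satisfies $\Lambda_0(\varpi t)\in V[t]$. Choose ten unknowns whose Jacobian minor is a unit, and give the others the values that they have for $\Lambda_0$. By Hensel's lemma over $K'$, there is a unique solution $\Lambda$ that reduces to $(\bar\omega,\bar\xi)$. The constraints imposed on $\Lambda$ say that each coordinate of $\Lambda(\varpi t)-\Lambda_0(\varpi t)$ in our basis of $V$ either vanishes or has valuation greater than a given number. They are invariant under $\mathrm{Gal}(K'/K)$, so uniqueness implies that $\Lambda(\varpi t)\in V[t]$.

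We have found a rational curve on $X$ over $K$, whose end points $z_0$ and $z_1$ reduce to $\bar y_0$ and $\bar y_1$. Write $z_0=ay_0+by_1+w$ with $w\in W$, so that $\nu(w)>0$. If $w=0$, then $z_0=y_0$. Otherwise, $f$ reduces to $ab(a+b)$ in the basis $(y_0,y_1,w)$, and Corollary~\ref{component} gives $z_0\sim y_0$. In the same way, $z_1\sim y_1$. Hence $y_0\sim y_1$, which is the desired contradiction.
\end{proof}

\section{The Hasse principle}

We use the notation of \S\ref{gluing}. In \S\S\ref{points}--\ref{proof}, we assume that $p\neq 3$, and we let $f$ be a locally isotropic cubic form in $n\geq 15$ variables over $F$. To prove Theorem \ref{main}~(i), we may suppose that the hypersurface $X$ that it defines is nondegenerate. By Koll\'ar's theorem, $X$ has a smooth point over every extension of $F$ over which it has a point.

\subsection{Local points}
\label{points}

Let $\cV$ be the set of valuations of $F$ that are nonnegative on $\cO_k$ and positive on $\pi$.

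\begin{lem}
\label{val}
One has $X(F_w^h)\neq\varnothing$ for all $w\in\cV$.
\end{lem}

\begin{proof}
If $v$ is a discrete valuation of $F$, then $X$ has a smooth point over the completion, hence over $F_v^h$. By Abhyankar's inequality, three other cases may occur for~$w$, and in each of them the residue field is algebraic over $\F_p$. If the value group is contained in $\Q$, Lemma \ref{norm} shows that anisotropic forms have at most $9$ variables. If it is $\Z^2$ ordered lexicographically, then $F_w^h$ contains $F_v^h$ for a discrete valuation~$v$.

In the last case, the value group is a dense subgroup of $\R$ isomorphic to $\Z^2$. Assume that $f$ is anisotropic over $F_w^h$. As $F$ is dense in $F_w^h$, the basis of Lemma~\ref{norm} can be chosen over $F$. On a suitable model, the nonzero coefficients of $f$ in this basis are units times monomials in local parameters $x,y$ at the center $P$ of $w$, and $w(x)$ and $w(y)$ are rationally independent. Then $w$ is the monomial valuation at $P$ attached to an ordering of $\Z^2$. Each of the finitely many inequalities expressing that the basis is weighted is either strict, or an identity in $\frac13\Z^2$. They all persist for a nearby ordering of $\Z^2$ of rank $2$. For the corresponding monomial valuation $w'$, the basis is still weighted, with the same anisotropic reductions of the $f|_{W_\chi}$. Looking at the terms of lowest valuation shows that $f$ is anisotropic over $F^h_{w'}$, which contradicts the previous case.
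\end{proof}

A compactness argument similar to the following one appears in \cite{HHKP}.

\begin{lem}
\label{model}
There are a model $S$, a finite set $\Sigma$ of nodes of its special fiber, and smooth points $y_\eta\in X(F_\eta^h)$ indexed by the generic points of the special fiber, such that the following holds for every closed point $P$. For each branch $\wp=(P,\eta)$, the image of $y_\eta$ in $X(F_\wp)$ comes from $X(F_P^h)$, and the point so obtained does not depend on $\wp$ if $P\notin\Sigma$.
\end{lem}

\begin{proof}
The set $\cV$ is the inverse limit of the special fibers of the models, and is compact for the constructible topology. For $w\in\cV$, the field $F_w^h$ is the union of the $F_\xi^h$, where $\xi$ runs over the centers of $w$ on the models. So Lemma \ref{val} gives such a center $\xi$ with $X(F_\xi^h)\neq\varnothing$. If $\xi$ is not closed, a point of $X(F_\xi^h)$ spreads out to an \'etale neighborhood of $\xi$ that has a section over a dense open subset of $\overline{\{\xi\}}$. It is thus defined over $F_P^h$ for almost all $P\in\overline{\{\xi\}}$. By compactness, there is a model on which $X(F_\xi^h)\neq\varnothing$ for all points $\xi$ of the special fiber.

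Choose smooth points $y_\xi\in X(F_\xi^h)$, in such a way that $y_P=y_\eta$ for all but finitely many branches $(P,\eta)$. For each remaining branch, blow up $P$, and then repeatedly the point $P'$ above $P$ on the strict transform of $\overline{\{\eta\}}$. The union of the fields $F^h_{P'}$ is the Henselization of $F$ at the rank $2$ valuation attached to the branch, which contains $F_\eta^h$. So $y_\eta$ is eventually defined over $F_{P'}^h$. We then stop, put $P'$ in $\Sigma$, and assign $y_P$ to the new components.
\end{proof}

\subsection{Global points}
\label{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $S$, $\Sigma$ and $(y_\eta)$ be as in Lemma \ref{model}. Let $P\in\Sigma$, and let $x$ and $x'$ be local equations of the two components $\eta$ and $\eta'$ through $P$. There is a unique real valuation $w_P$ centered at $P$ with $w_P(x)=1$ and $w_P(x')=\sqrt2$. Both $y_\eta$ and $y_{\eta'}$ are defined over $F_{w_P}^h$, and Theorem \ref{local} applies to the quadratic closure of this field. By Lemma \ref{reach}, some rational map $\Phi_P$ reaches both points over a finite tower $K_P$ of quadratic extensions of $F_{w_P}^h$. We may assume that these towers all have the same length. By weak approximation, there is a tower $F'$ of quadratic extensions of $F$ with $F'\otimes_FF_{w_P}^h\simeq K_P$ for all $P\in\Sigma$. In particular, $w_P$ has a unique extension $w'_P$ to $F'$.

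Choose a model $S'$ of $F'$ dominating $S$ such that, for all $P\in\Sigma$, the map $\Phi_P$ is defined and reaches the two points over $F'^h_{P'}$, where $P'$ is the center of $w'_P$. Let $\zeta$ be a generic point of the special fiber of $S'$, with valuation $v_\zeta$ and image $\xi\in S$. If $\xi\notin\Sigma$, Lemma \ref{model} provides a point of $X(F_\xi^h)$, and we let $y_\zeta$ be its image. If $\xi=P\in\Sigma$, we set
$$y_\zeta:=y_\eta\ \text{ if }\ v_\zeta(x')<\sqrt2\,v_\zeta(x),\qquad y_\zeta:=y_{\eta'}\ \text{ if }\ v_\zeta(x')>\sqrt2\,v_\zeta(x).$$
Note that this formula is also valid if $\xi$ is $\eta$ or $\eta'$.

Let $Q\in S'$ be a closed point. Assume that $Q$ lies above some $P\in\Sigma$, and that the two inequalities both occur among the components through $Q$. Then some monomial valuation centered at $Q$ takes the values $1$ and $\sqrt2$ on $x$ and $x'$. It extends~$w_P$, so $Q=P'$, and we set $\varphi_Q:=\Phi_P$. In all other cases, the points $y_\zeta$ attached to the components through $Q$ come from a single smooth point of $X(F'^h_Q)$, and Lemma~\ref{reach} gives a map $\varphi_Q$ that reaches it.

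Proposition \ref{glue} shows that $X(F')\neq\varnothing$. If $X$ has a pair of conjugate quadratic points over some field, the line through them either lies in $X$ or meets it in a third point, which is rational. Descending the tower, we conclude that $X(F)\neq\varnothing$.
\end{proof}

\subsection{Optimality}
\label{optimality}

The prime $p$ is now arbitrary. Our examples use a cover of a Tate curve that splits locally everywhere, as in \cite[Appendix]{CTPS}. The invariant $c(r)$ below is akin to the Brauer class exploited on cubic threefolds by Colliot-Th\'el\`ene and Pirutka \cite{CTP}.

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Set $q:=\pi^3$. Let $\cM$ be the field of meromorphic functions on the analytic multiplicative group over $k$, with coordinate $u$. The function fields $F\subset F'$ of the Tate curves $\G_m/q^\Z$ and $\G_m/q^{3\Z}$ are subfields of $\cM$, and $u\mapsto qu$ generates $\mathrm{Gal}(F'/F)$. A discrete valuation of $F$ is trivial or $p$-adic on $k$. Tate's uniformization \cite{Tate}, applied over its residue field in the first case and over its completion in the second, shows that it splits completely in $F'$.

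Let $g$ be an irreducible binary cubic form over $F$ that splits over $F'$. Dividing $g$ by its discriminant, we may assume that this discriminant is a cube. Then $g=\ell_0\ell_1\ell_2$ for linear forms $\ell_i$ over $F'$ with $\ell_0+\ell_1+\ell_2=0$. The substitution $u\mapsto qu$ permutes them cyclically, up to a common factor.

The series $\theta(u):=\sum_{j\in\Z}(-1)^jq^{j(j-1)/2}u^j$ satisfies $\theta(qu)=-u^{-1}\theta(u)$, so the function $\phi:=u\,\theta(\pi u)^3/\theta(u)^3$ belongs to $F$. Let $N$ be a nonsingular ternary cubic form over $k$ with integral coefficients, which reduces to the norm form of the cubic extension of the residue field $\F$ of $k$. The form in $14$ variables
$$f:=g(a,b)+\pi N(w_1)+\phi N(w_2)+\pi\phi N(w_3)+\pi\phi^2N(w_4)$$
is nonsingular, and it is locally isotropic since $g$ is. It suffices to show that $f$ is anisotropic, as one may then restrict it to general subspaces containing the $(a,b)$-plane.

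Assume that $f$ has a nontrivial zero over $F$. The $w_j$ are not all zero, as $g$ is anisotropic. Putting $a_i:=\ell_i(a,b)$ and rescaling the $w_j$, we get relations in $\cM$:
\begin{equation}
\label{rel}
a_0+a_1+a_2=0,\qquad a_0a_1a_2=\pi N(w_1)+uN(w_2)+\pi uN(w_3)+\pi u^2N(w_4).
\end{equation}
For $r\in\R$, let $v_r$ be the Gauss valuation of $\cM$ with $v_r(\pi)=1$ and $v_r(u)=r$. It depends continuously on $r$, and its value group is $\Gamma_r=\Z+\Z r$. The nonzero values of $N$ have valuation in $3\Gamma_r$.

If $r$ is irrational, the nonzero terms of the last sum in (\ref{rel}) have valuations in distinct nonzero classes modulo $3\Gamma_r$. So $v_r(a_0a_1a_2)$ is the least of these valuations, and this remains true for all $r$ by continuity. For irrational $r$, it also follows that the $v_r(a_i)$ are not all equal. One of them is then larger than the other two, and we let $c(r)\in\Z/3$ be its index. As our zero is defined over $F$, one has $c(r+3)\neq c(r)$. We will obtain a contradiction by showing that $c$ is constant on the irrational numbers close to any given $r_0\in\R$.

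This is clear by continuity if the $v_{r_0}(a_i)$ are not all equal. Assume that they are. Then $r_0=m/e$ with $m$ and $e>0$ coprime, and the residue field of $v_{r_0}$ is $\F(z)$, where $z$ is the class of $u^e/\pi^m$. The exponents of $\pi$, $u$, $\pi u$ and $\pi u^2$ represent the four lines of $(\Z/3)^2$. Hence exactly one of these monomials has valuation in $3\Gamma_{r_0}$, and it is a cube times $(u^e/\pi^m)^\epsilon$ with $\epsilon=\pm1$. Dividing (\ref{rel}) by $a_0$ and $a_0^3$ and reducing gives
$$\bar a_0+\bar a_1+\bar a_2=0,\qquad\bar a_0\bar a_1\bar a_2=z^\epsilon\,\bar N(\bar w)\quad\text{in }\F(z).$$
Write $(\bar a_0:\bar a_1:\bar a_2)=(A_0:A_1:A_2)$, where the $A_i$ are pairwise coprime binary forms of the same degree. At each closed point of $\P^1_\F$, the order of $\bar N(\bar w)$ times the degree of the point is divisible by $3$. So the contribution of a closed point to the degree of $A_0A_1A_2$ is congruent modulo $3$ to $\epsilon$ at $z=0$, to $-\epsilon$ at $z=\infty$, and to $0$ elsewhere. The index of the form $A_i$ that vanishes at $0$ (resp.\ at $\infty$) is the value of $c$ just above (resp.\ just below) $r_0$. If these indices differed, the degrees of the three $A_i$ would be congruent to $\epsilon$, $-\epsilon$ and $0$. This is absurd, and the proof is complete.
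\end{proof}

\begin{thebibliography}{99}

\bibitem{Berkovich}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{tori}
J.-L. Colliot-Th\'el\`ene, D.~Harbater, J.~Hartmann, D.~Krashen, R.~Parimala and V.~Suresh, \emph{Local-global principles for tori over arithmetic curves}, Algebr. Geom. 7 (2020), 607--633.

\bibitem{CTPS}
J.-L. Colliot-Th\'el\`ene, R.~Parimala and V.~Suresh, \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. 87 (2012), 1011--1033.

\bibitem{CTP}
J.-L. Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension $3$: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 371--397.

\bibitem{Coray}
D.~F. Coray, \emph{Algebraic points on cubic hypersurfaces}, Acta Arith. 30 (1976), 267--296.

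\bibitem{HH}
D.~Harbater and J.~Hartmann, \emph{Patching over fields}, Israel J. Math. 176 (2010), 61--107.

\bibitem{HHKP}
D.~Harbater, J.~Hartmann, V.~Karemaker and F.~Pop, \emph{A comparison between obstructions to local-global principles over semiglobal fields}, arXiv:1903.08007.

\bibitem{HHK09}
D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009), 231--263.

\bibitem{HHK15}
D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Local-global principles for torsors over arithmetic curves}, Amer. J. Math. 137 (2015), 1559--1612.

\bibitem{Hooley}
C.~Hooley, \emph{On nonary cubic forms}, J. Reine Angew. Math. 386 (1988), 32--98.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu 1 (2002), 467--476.

\bibitem{Lang}
S.~Lang, \emph{Algebraic groups over finite fields}, Amer. J. Math. 78 (1956), 555--563.

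\bibitem{Madore}
D.~A. Madore, \emph{\'Equivalence rationnelle sur les hypersurfaces cubiques de mauvaise r\'eduction}, J. Number Theory 128 (2008), 926--944.

\bibitem{Manin}
Yu.~I. Manin, \emph{Cubic forms}, second edition, North-Holland, 1986.

\bibitem{Selmer}
E.~S. Selmer, \emph{The Diophantine equation $ax^3+by^3+cz^3=0$}, Acta Math. 85 (1951), 203--362.

\bibitem{SGA4}
\emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{Springer}
T.~A. Springer, \emph{Some properties of cubic forms over fields with a discrete valuation}, Indag. Math. 17 (1955), 512--516.

\bibitem{Tate}
J.~Tate, \emph{A review of non-Archimedean elliptic functions}, in Elliptic curves, modular forms and Fermat's last theorem, International Press, 1995, 162--184.

\bibitem{Tian}
Z.~Tian, \emph{Hasse principle for three classes of varieties over global function fields}, Duke Math. J. 166 (2017), 3349--3424.

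\end{thebibliography}

\end{document}
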